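# The Auslander conjecture in dimension eight and in index four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a group acting properly and cocompactly on $\mathbb R^n$ by affine maps is virtually polycyclic in two cases:

(a) $n\le 8$;

(b) $n$ is arbitrary, and the linear part preserves a quadratic form of signature $(p,q)$ with $q\le4$.

The previous bounds were $n\le6$ and $q\le2$. A tracking lemma reduces both cases to three representations, of $SO(4,3)$, $G_2$ and $SO(3,3)$. A growth bound for the linear part then shows that the translates of a compact set cannot cover the space. For non-split extensions, we additionally construct words on which the extension cocycle cancels exactly.

## 1. Introduction

### 1.1. Literature review

An affine crystallographic group is a subgroup $\Gamma\subset\mathrm{Aff}(\mathbb R^n)$ acting properly discontinuously and cocompactly. Up to finite index, these are the fundamental groups of closed complete affine manifolds. The Auslander conjecture [Aus] says that $\Gamma$ is virtually polycyclic; see [DDGS] for its history.

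In low dimensions, the conjecture was proved by Fried and Goldman for $n\le3$ [FG], by Tomanov for $n\le5$ [Tom], and by Abels, Margulis and Soifer for $n\le6$ [AMS20]. For linear part in $O(p,q)$, the case $q=0$ is Bieberbach's theorem, $q=1$ is due to Goldman and Kamishima [GK], and $q=2$ to Abels, Margulis and Soifer [AMS05].

Properness alone is not enough. Free groups act properly with linear part Zariski dense in $SO(2,1)$ [Mar], in $SO(4,3)$ [AMS02], and in many other groups [Smi]. Cocompactness usually enters through cohomological dimension, which compares $n$ with the dimension of a symmetric space. This comparison says nothing for $SO(4,3)$ and split $G_2$ on $\mathbb R^7$, whose symmetric spaces have dimensions $12$ and $8$. There are also obstructions for surface groups with Hitchin linear part [DZ], one of them based on entropy [Lab]. They rely on uniform hyperbolicity, which a crystallographic group is not known to have.

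A second difficulty is that the linear part need not be completely reducible. Its off-diagonal blocks are then not controlled by the diagonal ones. In dimension eight and in index four, both difficulties occur together.

### 1.2. Main results

**Theorem 1** (dimension at most eight). *Every affine crystallographic group of $\mathbb R^n$, $n\le8$, is virtually polycyclic.*

**Theorem 2** (index at most four). *Every affine crystallographic group with linear part in $O(p,q)$, $q\le4$, is virtually polycyclic. Hence so is the fundamental group of every closed complete flat pseudo-Riemannian manifold of such a signature.*

Section 2 removes the solvable normal part of $\Gamma$ and prepares estimates for long products. Section 3 shows that a counterexample has one of the *exceptional modules* as a composition factor:
$$\mathbb R^{4,3}\ \text{ for } SO(4,3)\text{ or split }G_2,\qquad \mathbb R^{3,3}\ \text{ for } SO(3,3).$$

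Section 4 bounds the growth of the linear part, and shows that covering a large ball would violate this bound. Section 5 treats an invariant subspace lying below the exceptional factor. There we do not estimate the off-diagonal block. We instead find an orbit that passes four times through the same group element, at the vertices of a parallelogram, so that the block cancels. Section 6 assembles the proofs, and Section 7 describes what remains open.

## 2. Preparations

### 2.1. The reduced space

A discrete virtually solvable subgroup of $\mathrm{Aff}(\mathbb R^n)$ is virtually polycyclic. So we assume that $\Gamma$ satisfies the hypothesis of Theorem 1 or 2 and is not virtually solvable, and we seek a contradiction.

Algebraic groups are identified with the identity components of their real points. Projections to simple factors are taken modulo finite centers. Passing to finite index, we assume that $\Gamma$ is torsion-free and Zariski dense in a connected algebraic group $\hat G$. The unipotent radical of $\hat G$ is transitive on $\mathbb R^n$ [GH]. The following reduction is of the kind used in [Tom].

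**Lemma 2.1** (reduced space). *There is a connected normal unipotent subgroup $U_0\subset\hat G$ with the following property. Let $\Lambda$ and $G$ be the groups of transformations of $X=U_0\backslash\mathbb R^n$ induced by $\Gamma$ and $\hat G$. Let $G=L\ltimes U$ be a Levi decomposition, and $S$ the product of the noncompact simple factors of $L$. Then $\Lambda$ is not virtually solvable, it acts properly and cocompactly on $X$, and $\Lambda\to S$ has finite kernel and discrete image.*

*Proof.* Choose $X$ of least dimension such that $\Lambda$ acts properly and $\Gamma\to\Lambda$ has virtually solvable kernel. Let $\Lambda_0=\Lambda\cap\mathrm{Rad}\,G$. Its Zariski closure is normal in $G$; let $U_1$ be its unipotent radical. A reductive subgroup of $G$ has a fixed point in $X$, and $G$ is transitive. Hence $\Lambda_0$ preserves every $U_1$-orbit.

The Hirsch length of $\Lambda_0$ is at least $\dim U_1$ [Rag, Lemma 4.36]. By properness it is at most the dimension of these contractible orbits. So equality holds, and $\Lambda_0$ is cocompact on each orbit. The submersion $\Lambda_0\backslash X\to U_1\backslash X$ has compact connected fibers, so it is proper. Thus $\Lambda/\Lambda_0$ acts properly on $U_1\backslash X$. By minimality, $\Lambda_0$ is finite.

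The closure of the image of $\Lambda$ in $G/\mathrm{Rad}\,G$ has solvable identity component [Rag, Theorem 8.24]. This component is normal by Zariski density, so it is trivial. ∎

Let $o\in X$ be fixed by $L$, write $X=U/H$, and let $\ell:G\to L$ be the projection. Let $\mathfrak u_i$ be the lower central series of $\mathfrak u$. Choose an $L$-invariant complement $W_i\subset\mathfrak u_i$ of $\mathfrak u_{i+1}+\mathfrak h$ in $\mathfrak u_i+\mathfrak h$. Then $(w_i)\mapsto e^{w_1}e^{w_2}\cdots o$ identifies $W=\bigoplus W_i$ with $X$, equivariantly for $L$. Each $g\in G$ acts by
$$w_i\mapsto \ell(g)w_i+p_i(g;w_1,\dots,w_{i-1}),\tag{2.1}$$
with polynomials $p_i$ of bounded degree. The module $W\cong T_oX$ is a quotient of $\mathbb R^n$, and every simple factor of $S$ acts nontrivially on it.

Let $d(\cdot)$ denote the dimension of the symmetric space. Comparing virtual cohomological dimensions gives
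$$\dim X\le d(S_b)\tag{2.2}$$
for every product $S_b$ of factors of $S$ to which $\Lambda$ projects discretely with finite kernel.

Let $G'$ and $\hat G'$ be the last terms of the derived series. Then $\Lambda'=\Lambda\cap G'$ and $\Gamma'=\Gamma\cap\hat G'$ are Zariski dense in them, and $\Lambda/\Lambda'$ is solvable.

### 2.2. Hyperbolic products

Let $J$ be an algebraic group, and let $v$ lie in the Lie algebra of a split torus of $J$. The signs of the eigenvalues of $\mathrm{ad}\,v$ define subgroups $J^-,J^0,J^+$. The *big cell* $J^-J^0J^+$ is Zariski open, and we write its elements as $g=g^-[g]g^+$. We call $g$ *$\varepsilon$-hyperbolic* if $g^\pm$ are within $\varepsilon$ of $1$ and
$$\|\mathrm{Ad}[g]|_{\mathfrak j^-}\|\le\varepsilon,\qquad \|\mathrm{Ad}[g]^{-1}|_{\mathfrak j^+}\|\le\varepsilon .$$
For a group element, $O(\varepsilon)$ refers to its distance from $1$. The next two lemmas are versions of the standard estimates for products of proximal maps [AMS95, Ben, Qui].

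**Lemma 2.2** (splitting along a word). *Let $\varepsilon$ be small.*

*(a) Suppose that $g^+$ lies in a fixed compact set and $g'$ is $\varepsilon$-hyperbolic. Then $[gg']=[g]e[g']$ and $(gg')^-=g^-[g]u[g]^{-1}$, where $e\in J^0$, $u\in J^-$ and $(gg')^+$ are $O(\varepsilon)$.*

*(b) If $g_1,\dots,g_k$ are $\varepsilon$-hyperbolic, then*
$$g_j=c_{j-1}d_jc_j^{-1},\qquad d_j=[g_j]e_j\in J^0,$$
*where $c_0\in J^-$, $c_k\in J^+$, and all $c_j,e_j$ are $O(\varepsilon)$, uniformly in $k$.*

Note that $c_0$, $c_k$ and $d_1\cdots d_k$ depend only on the product $g_1\cdots g_k$.

*Proof.* (a) Write $g^+g'^-=ueu'$, with $u,e=O(\varepsilon)$ and $u'\in J^+$ bounded. Move $u$ to the left of $[g]$ and $u'$ to the right of $[g']$.

(b) By (a) and its mirror image, $x_j=(g_{j+1}\cdots g_k)^-$ and $y_j=(g_1\cdots g_j)^+$ are $O(\varepsilon)$. Decomposing $y_jx_j$ gives $c_j\in x_jJ^+\cap y_j^{-1}J^-J^0$. Then $d_j=c_{j-1}^{-1}g_jc_j$ lies in $J^0J^+\cap J^-J^0=J^0$, and it equals $[g_j][g_j^+x_j]$. ∎

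Let $A=\exp\mathfrak a$ be a maximal split torus of $S$. Weights are restricted weights unless stated otherwise, and we scale the norm on $\mathfrak a$ so that those of $W$ have norm at most one. Let $w_0\in S$ represent the longest Weyl element, and put $\iota=-w_0$ on $\mathfrak a$. Let $\mu(g)\in\mathfrak a^+$ be the Cartan projection of the $S$-component of $g$.

Apply Lemma 2.2 to $J=L$, with $v$ in the open chamber and a fixed small $\varepsilon$. Call $\gamma\in\Lambda$ *hyperbolic* if $\ell(\gamma)$ is $\varepsilon$-hyperbolic, and let $e^{a(\gamma)}$ be the $A$-component of $[\ell(\gamma)]$. For a word in hyperbolic letters, let $e^{a_j}$ be the $A$-component of $d_j$. Then
$$|a_j-a(g_j)|\le1,\qquad \mu(g_1\cdots g_k)=\textstyle\sum a_j+O(1).\tag{2.3}$$
If two words have the same product, their first letters satisfy
$$\ell(g_1^{-1}g_1')=c_1d_1^{-1}d_1'c_1'^{-1}.\tag{2.4}$$
By discreteness, the product determines $g_1$ up to boundedly many choices once $a(g_1)$ is known to lie in a given unit ball. Hence:

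(2.5) *If $E$ is a set of hyperbolic elements with $a(E)$ in a unit ball, there are at least $(|E|/C)^k$ distinct products of $k$ letters of $E$. Here $C$ does not depend on $E$.*

**Lemma 2.3** (markers). *Let $h\in\Lambda'$ be loxodromic in $S$, and choose $A$ so that the hyperbolic part of $\ell(h)$ is $e^{a(h)}$, $a(h)\in\mathfrak a^+$. For each large $m$ there is a finite set $F_m\subset\Lambda'$ with the following property. For every $\gamma\in\Lambda$ there are $f,f'\in F_m$ such that $f\gamma f'$ is hyperbolic and*
$$a(f\gamma f')=\mu(\gamma)+2m\,a(h)+O(1),$$
*with error independent of $\gamma$ and $m$.*

We refer to the passage from $\gamma$ to $f\gamma f'$ as *marking*. It is boundedly many to one.

*Proof.* For each simple root, take a proximal irreducible representation of $S$ whose highest weight is a multiple of the fundamental weight. Given a unit-norm endomorphism $T$ of each, the highest matrix coefficients of all $fTf'$ are nonzero for Zariski generic $f,f'$. By compactness, finitely many pairs from $\Lambda'$ suffice to make each of these coefficients of $f\gamma f'$ comparable to the norm. Then $\ell(f\gamma f')$ lies in the big cell, with bounded $\pm$ parts and $A$-component $e^{\mu(\gamma)+O(1)}$. Multiply on both sides by $h^m$. ∎

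We also use Benoist's theorem [Ben]. For a Zariski dense subgroup of a reductive group, the closed cone spanned by the Jordan projections is convex. In a semisimple group, it is also $\iota$-invariant and has nonempty interior.

## 3. Reduction to the exceptional modules

This section first builds long words whose neutral parts follow a prescribed curve. Then it makes two such words collide, contradicting properness. Finally, it lists the cases that escape both this argument and (2.2).

### 3.1. Tracking lemma

Let $J$ be a perfect connected normal algebraic subgroup of $G$, with Levi factor $D_0S_0K_0\subset L$. Here $K_0$ is compact, $S_0\ne1$ is a product of factors of $S$, and $D_0$ is a possibly empty product of further factors, each locally isomorphic to $SL_2(\mathbb R)$. Let $\Delta\subset\Lambda\cap J$ be Zariski dense in $J$, with dense projection to $D_0$. Let $A_0$ be a maximal split torus of $S_0$.

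Call $h\in\Delta$ *admissible* if its $D_0$-component is elliptic and its hyperbolic part is conjugate to $e^v$, where no nonzero weight of $A_0$ on $\mathfrak j$ vanishes on $v\in\mathfrak a_0$. Such elements exist by Lemma A.2. Fix one, and conjugate $L$ and $o$ so that its hyperbolic part is $e^v$. Then
$$J^0=A_0\times N,\qquad N=D\ltimes U^0,\qquad D=D_0M_0,$$
where $M_0\supset K_0$ is compact and $U^0$ is unipotent.

**Lemma 3.1** (tracking). *Let $\Omega$ be a compact subset of the big cell of $J$. There are $\nu\in U^0$, commuting with $M_0$, and a compact set $\mathcal K\subset J^0$ with the following property. For all $g\in\Omega$ and $k\ge1$ there is $\gamma\in\Delta$ such that*
$$g\gamma=q\,m\,u,\qquad m\in\nu^kA_0\mathcal K .$$
*Here $q\in J^-$ is within $1$ of $g^-$, and $u\in J^+$ is bounded. The norms of $\mathrm{Ad}\,m$ on $\mathfrak j^-$ and of $\mathrm{Ad}\,m^{-1}$ on $\mathfrak j^+$ tend to $0$ uniformly as $k\to\infty$.*

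The idea is to view $N$ at a large scale, as in [Pan]. There the errors of Lemma 2.2 are small and the available letters fill an open set. So each letter can correct the error left by the previous one.

*Proof.* Choose a $D$-invariant linear grading of $\mathfrak u^0$ complementary to its lower central series. Let $\delta_t$ be the associated dilations of $N$, acting trivially on $D$. As $t\to\infty$, the group law transported by $\delta_t^{-1}$ converges locally uniformly to that of $N_\infty=D\ltimes U_\infty$, where $U_\infty$ is the graded group. For $\gamma$ in the big cell, let $s_t(\gamma)$ be the image under $\delta_t^{-1}$ of the $N$-component of $[\gamma]$.

Fix a nonprincipal ultrafilter on the integers $t\geq1$. Let $\Sigma\subset N_\infty$ be the set of ultralimits of $s_t(\gamma_t)$, where $\gamma_t\in\Delta$ is $\varepsilon_t$-hyperbolic and $\varepsilon_t\to0$ along the ultrafilter. It is a closed semigroup by Lemma 2.2(a).

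*Step 1: $\Sigma\supset D^\circ$.* Along a sequence $m\to\infty$, the $D$-component of $h^m$ tends to $1$. For $f\in\Delta$ in the big cell, $h^mfh^m$ is eventually $\varepsilon$-hyperbolic for any given $\varepsilon$. So $\Sigma$ contains the $D$-component of $[f]$. Apply Lemma A.1 to the closed semigroup generated by these components.

*Step 2: linear drift.* Let $Q$ be an irreducible quotient of the $D$-module $\mathfrak u^0/[\mathfrak u^0,\mathfrak u^0]$. We find an infinite word in finitely many $\varepsilon$-hyperbolic letters whose prefixes have bounded $D$-components and linearly growing $Q$-components.

If the unipotent part of $h$ is nontrivial in $Q$, use powers of $h$. Otherwise $h^m\to1$ in $D\ltimes Q$ along a sequence. Let $T\subset D\ltimes Q$ be the closed semigroup generated by the images of the $[f]$. As in Step 1, its elements are approximated by images of $\varepsilon$-hyperbolic elements, for every $\varepsilon$. Its projection to $D$ is dense in an open subgroup. By Lemma A.1, $T$ contains elements with bounded $D$-components and translation parts $\tau_i\to\infty$.

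Fix a small neighborhood $O$ of $1$ in $D^\circ$. Suppose that a running $D$-component in $O$ is multiplied by one of these elements. By compactness, a letter from a fixed finite set $T_0\subset T$ brings it back well inside $O$. Take $|\tau_i|$ much larger than the translation parts in $T_0$, and alternate this element with such corrections. Each round adds a vector within $|\tau_i|/2$ of $\tau_i$. The same holds for sufficiently good approximations from $\Delta$.

*Step 3: an interior point.* Take the prefix of length $\lfloor\theta t\rfloor$ of that word, where $0<\theta<1$. Multiply it on both sides by slowly growing powers of $h$, pass to the limit, and remove the $D$-component using Step 1. We get an element of $\Sigma\cap U_\infty$ of size $O(\theta)$ whose $Q$-component has norm at least $c\theta$. Letting $\theta\to0$ gives a ray $\exp(\mathbb R_+Y)\subset\Sigma$ with $Y$ nonzero in $Q$.

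The set of all $Y$ generating rays in $\Sigma\cap U_\infty$ is $D^\circ$-invariant. So it spans the abelianization and generates the Lie algebra. By the accessibility theorem [SJ], $\Sigma\cap U_\infty$ has nonempty interior.

Some interior point is fixed by $M_0^\circ$. Indeed, suppose that one is fixed modulo the $i$-th term of the lower central series. Work modulo the next term, and write it as $s_0z$, with $s_0$ fixed and $z$ central. The set of $z'$ such that $s_0z'$ is the image of an interior point is open and $M_0^\circ$-invariant. So a finite average of its points $z_j$ is fixed, and $\prod_j(s_0z_j)$ completes the induction. Call the resulting point $\nu_\infty$. It is fixed by $M_0$, since $M_0^\circ A_0$ is Zariski dense in $M_0A_0$.

*Step 4: feedback.* Choose a compact set $\Omega_D\subset D^\circ$ containing $1$ such that, for $g\in\Omega$, the $D$-component of $[g]$ lies in $m_g\Omega_D$ with $m_g\in M_0$. Choose a compact neighborhood $O'$ of $\Omega_D$ in $N_\infty$ with $O'^{-1}\nu_\infty\subset\Sigma$. Fix a small $\varepsilon$ and then a suitable large $t$. Every point of $O'^{-1}\nu_\infty$ is then within $\varepsilon$ of some $s_t(\gamma)$ with $\gamma$ $\varepsilon$-hyperbolic. Put $\nu=\delta_t\nu_\infty$.

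Let $r_k$ be the rescaled $N$-component of $\nu^{-k}m_g^{-1}[g\gamma_1\cdots\gamma_k]$. Then $r_0\in O'$. Given $r_k\in O'$, choose $\gamma_{k+1}$ with $s_t(\gamma_{k+1})$ close to $r_k^{-1}\nu_\infty$. By Lemma 2.2(a), $r_{k+1}$ is close to $1$, so it lies in $O'$. The same lemma gives the remaining assertions. ∎

### 3.2. Collisions

In this subsection, $w_0$ is the longest Weyl element of $S_0$.

**Proposition 3.2** (collisions). *Neither of the following can hold.*

*(a) The only point of the orbit $Jo$ fixed by $M_0A_0$ is $o$.*

*(b) The element $w_0$ acts trivially on $W^{M_0A_0}$, and no weight of $W$ is negative on both $v$ and $w_0v$.*

Part (b) plays the role of Margulis' opposite sign lemma [Mar]; the condition on $w_0$ is the one in [Smi]. Here $U$ may be nonabelian, and the second condition handles the nonzero weights fixed by $w_0$.

*Proof.* The point $x_k=\nu^ko$ is fixed by $M_0A_0$, and $m^{-1}x_k$ is bounded for $m\in\nu^kA_0\mathcal K$.

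(a) Here $x_k=o$. Take $g=1$ in Lemma 3.1. The unbounded elements $\gamma=qmu$ map the bounded points $u^{-1}m^{-1}o$ to the bounded points $qo$, contradicting properness.

(b) For each $q$ in the unit ball of $J^-$, choose $f\in\Delta$ with $w_0^{-1}q^{-1}f$ in the big cell. We may arrange that these elements and $1$ lie in a compact subset $\Omega$ of that cell. For each $k$, apply Lemma 3.1 twice:
$$\gamma=qmu,\qquad w_0^{-1}q^{-1}f\gamma'=q'm'u'.$$
Write $q'=q_1q_2$, where $w_0q_1w_0^{-1}\in J^+$ and $q_2$ involves only the weights negative on both $v$ and $w_0v$. These weights do not occur in $T_{x_k}X\cong W$, so $q_2$ fixes $x_k$. So does $w_0$. Hence, for $x=qw_0q'x_k$, both points
$$(f\gamma')^{-1}x=u'^{-1}m'^{-1}x_k,\qquad \gamma^{-1}x=u^{-1}(m^{-1}w_0q_1w_0^{-1}m)\,m^{-1}x_k$$
are bounded. Up to bounded factors, the $S_0$-component of $\gamma^{-1}f\gamma'$ is that of $m^{-1}w_0m'$, which tends to infinity. This contradicts properness. ∎

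### 3.3. Small representations

Under either hypothesis, $\mathbb R^n$ has at most eight nonzero weights, counted with multiplicity. For Theorem 2 this is because the positive weight spaces span an isotropic subspace. By the *index* of an orthogonal module we mean the maximal dimension of an isotropic subspace.

Let $S_i$ be a simple factor of $S$, and let $M_iA_i$ be the centralizer of its split torus. Call $S_i$ *harmless* if its $w_0$ acts trivially on $W^{M_iA_i}$ and fixes at most one nonzero weight of $A_i$ on $W$.

If $w_0\neq-1$, the restricted root system is $A_r$ with $r\ge2$, $D_{2r+1}$ with $r\geq2$, or $E_6$. Counting Weyl orbits leaves only the following nontrivial irreducible modules, up to duality:
$$(SL_k\mathbb R,\mathbb R^k),\quad (SL_3\mathbb C,\mathbb C^3),\quad(SL_4\mathbb C,\mathbb C^4),\quad (SL_3\mathbb R,\ \mathrm{Sym}^2\text{ or }\mathfrak{sl}_3),\quad (SL_4\mathbb R,\Lambda^2=\mathbb R^{3,3}).\tag{3.1}$$
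An orthogonal module built from these has index at least $3$. Equality holds only for $\mathbb R^3\oplus\mathbb R^{3*}$, $\mathfrak{sl}_3$ and $\mathbb R^{3,3}$.

**Lemma 3.3** (small modules). *Let $S_1$ be a factor that is neither harmless nor locally $SL_2(\mathbb R)$. Then $W$ contains a sum $E$ of distinct nontrivial irreducible $S_1$-modules such that $\dim E\ge6$, and every orthogonal module containing $E$ has index at least $3$. Moreover, either $\dim E>d(S_1)$ or $E$ is exceptional.*

*Proof.* If $w_0\ne-1$, then (3.1) leaves $\mathbb R^{3,3}$ and the modules $\mathbb R^3\oplus\mathbb R^{3*}$, $\mathrm{Sym}^2$, $\mathfrak{sl}_3$ of $SL_3(\mathbb R)$, for which $d=5$.

If $w_0=-1$, choose an irreducible $E$ such that $w_0$ is nontrivial on $E^{M_1A_1}$. Its complexification has an absolute zero weight. If $S_1$ is a complex group, the bound on weights leaves only $SL_2(\mathbb C)$, since $w_0$ is trivial on the zero weight space of $\mathbb C^5$. Then $d=3$, and $E$ is either the adjoint module, of signature $(3,3)$, or has at least three positive weights.

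Now let $S_1$ be absolutely simple, with maximal unipotent subalgebra $\mathfrak n$. All absolute short roots are weights of $E_{\mathbb C}$. If all roots are weights, then $E$ has at least $\dim\mathfrak n\ge3$ positive weights, and $\dim E>2\dim\mathfrak n\ge d(S_1)$.

Otherwise the reflections in long roots act trivially on the zero weight space. In types $C_r$, $F_4$ and $B_{2r}$, the element $-1$ is a product of such reflections. So the type is $G_2$ or $B_{2r+1}$, and $E$ is the standard module. A vector fixed by $M_1A_1$ forces the real form to be split. The bound on weights gives $E=\mathbb R^{4,3}$. ∎

**Proposition 3.4** (exceptional factor). *For some factor $S_1$, the only nontrivial $S_1$-constituent of $\mathbb R^n$ is one exceptional module $V_e$, and it occurs in $W$.*

*Proof.* Suppose first that every non-harmless factor is locally $SL_2(\mathbb R)$. Let there be $r\ge0$ of them, with product $S_b$. Each has a constituent of dimension at least $3$, so $\dim X\ge3r$. Also $\dim X>0$, so $\dim X>d(S_b)$.

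Let $D_0$ be the identity component of the closure of the projection of $\Lambda$ to $S_b$. It is a product of factors. By (2.2), its preimage in $\Lambda$ is an infinite normal subgroup. Passing to finite index and to iterated commutators gives $\Delta$ and $J$ as in Section 3.1. The group $S_0$ is a product of harmless factors, and it is nontrivial because $\Lambda$ is discrete in $S$. We now verify Proposition 3.2(b), which is a contradiction.

If $D_0=1$, take a generic $\iota$-fixed vector $v_0$ in the interior of the Benoist cone of $\Delta$. Every weight not fixed by $w_0$ has opposite nonzero values on $v_0$ and $w_0v_0$. Perturb $v_0$ so that the nonzero fixed weight of each factor, when there is one, becomes positive. Then choose an admissible $h$ with $v$ close to this direction.

If $D_0\ne1$, at most one factor of $S_0$ has $w_0\ne-1$. It is some $SL_k(\mathbb R)$, and its nontrivial part in $W$ is a single standard module. Indeed, $D_0$ leaves such factors at most five dimensions in Theorem 1, and index at most three in Theorem 2; now use (3.1). Take any admissible $h$, and replace it by $h^{-1}$ if necessary so that at least half of its eigenvalues on $\mathbb R^k$ have modulus greater than $1$. This gives (b).

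So there is a factor $S_1$ as in Lemma 3.3. There is no room, in dimension or in index, for a repeated nontrivial $S_1$-constituent of $\mathbb R^n$. Hence the other noncompact factors act only on the $S_1$-fixed vectors. These form a space of dimension at most $2$, or of index at most $1$. So $S$ has at most one other factor $S_2$, and its nontrivial part in $W$ has dimension at least $d(S_2)$. If $\dim E>d(S_1)$, then $\dim X>d(S)$, contradicting (2.2). So $E$ is exceptional. It uses six nonzero weights, which leaves too few for another nontrivial $S_1$-constituent. ∎

**Proposition 3.5** (two remaining cases). *One of the following holds.*

*(I) The linear part of $\Gamma$ is orthogonal and completely reducible, and $V_e^\perp$ has index at most $1$. No isotropic subspace other than $0$ is invariant.*

*(II) There are invariant subspaces $V_1\subset V_2$ such that $\hat G'$ acts trivially on the vector space $V_1$ and on the affine space $\mathbb R^n/V_2$. There is an invariant splitting $V_2/V_1=V_e\oplus V_c$. The group $\hat G$ preserves the quadratic form on $V_e$ and a definite form on $V_c$, and $\hat G'$ fixes no nonzero vector of $V_c$.*

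*Proof.* For Theorem 2, let $I$ be a maximal invariant isotropic subspace. Then $I^\perp/I$ is completely reducible and contains $V_e$, so $\dim I\le1$. If $I=0$, we have (I). Otherwise the complement of $V_e$ in $I^\perp/I$ is definite. Let $V_c$ be the sum of its constituents on which $\hat G'$ is nontrivial. Take $V_1=I$, and let $V_2$ be the preimage of $V_e\oplus V_c$.

For Theorem 1, the composition factors of $\hat G'$ other than $V_e$ are trivial. The only alternative is $\mathbb R^{3,3}$ together with $(SL_2\mathbb R,\mathbb R^2)$. But then a generic element of $\Gamma$ has no eigenvalue $1$, so it has a fixed point.

Let $V_2$ be the span of all $gx-x$, with $g\in\hat G'$ and $x\in\mathbb R^n$. Since $\hat G'$ is perfect, $V_2$ has no trivial quotient. So $V_2/V_1=V_e$, where $V_1$ is the subspace of $\hat G'$-fixed vectors. For the same reason, the image of $\hat G'$ in $GL(V_2)$ contains all the shears $\mathrm{Hom}(V_e,V_1)$. It remains to exclude a nontrivial scaling of $V_e$.

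Suppose there is one. By Benoist's theorem, some $h\in\Gamma$ has at least four eigenvalues of modulus greater than $1$ on $V_e$. Choose a Levi subgroup containing the semisimple part of $h$, with fixed point $x$, and regard $V_e$ as a submodule for it. Let $E\subset V_e$ be the sum of the four highest weight spaces. Then
$$E+w_0E=V_e,\qquad \dim(E\cap w_0E)=8-\dim V_e\ge\dim V_1 .$$
Composing $w_0$ with a shear shows that $E+fE=V_2$ for Zariski generic $f\in\Gamma'$.

The points $x_k=h^kx$ grow polynomially, and $fx_k-x_k\in V_2$. So $f(x_k+e_k)=x_k+e_k'$ for some $e_k,e_k'\in E$ of polynomial size. Since $h^{-k}$ contracts $E$ exponentially, $h^{-k}fh^k$ maps a point near $x$ to a point near $x$. For generic $f$ these elements are unbounded, contradicting properness. ∎

## 4. Growth and covering

### 4.1. Preparations for counting

In case (I), $X$ is an affine space. Put $X_1=V=X$, and let $X_0$ be a point.

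In case (II), put $X_1=U_0\backslash\mathbb R^n/V_1$ and $X_0=U_0\backslash\mathbb R^n/V_2$. The stabilizer in $U_0$ of a point of $\mathbb R^n/V_2$ acts on the corresponding copy of $V_2/V_1$ by a subspace of translations. This subspace is independent of the point, because the unipotent radical is transitive and acts trivially on $V_2/V_1$. So $X_1\to X_0$ is an affine bundle. Its fiber $V$ is a quotient module of $V_2/V_1$ containing $V_e$.

In both cases we trivialize $X_1=X_0\times V$. Elements of $\Lambda$ map fibers to fibers affinely, with linear part $\ell(\gamma)$, and $\Lambda'$ preserves each fiber. The centralizer of $S$ in $L$ acts isometrically on $V$. The nonzero weights of $V$ and of $W$ are the same. They are simple and come in opposite pairs. Put
$$\chi(a)=\tfrac12\sum_\lambda|\lambda(a)|,\qquad \bar a=\tfrac12(a+\iota a),\qquad \mathcal N(a)=\#\{\gamma\in\Lambda:|\mu(\gamma)-a|\le1\}.$$

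If $V_e=\mathbb R^{4,3}$, then $\iota=1$ and no weight changes sign on $\mathfrak a^+$. We call $\mathfrak a^+$ the only *type*.

If $V_e=\mathbb R^{3,3}$, the chamber of $S_1$ is $\lambda_1\ge\lambda_2\ge|\lambda_3|$. The involution $\iota$ negates $\lambda_3$ and fixes the other pairs of weights, so
$$\chi(\bar a)=\chi(a)-|\lambda_3(a)|.\tag{4.1}$$
There are two types, the subcones $\pm\lambda_3\ge0$ of $\mathfrak a^+$.

Fix a type $\mathcal C$, and let $\Phi$ be the set of weights positive in its interior. By Benoist's theorem, we may take the element $h$ of Lemma 2.3 with $a(h)$ in this interior. We take $m$ there so large that marking an element with $\mu(\gamma)\in\mathcal C$ gives $\lambda(a(f\gamma f'))\ge3$ for all $\lambda\in\Phi$.

### 4.2. Growth bound

**Lemma 4.1** (symmetrization). *There is $C$ with the following property. For each $a\in\mathfrak a^+$, there are arbitrarily large $m$ and sets $F\subset\Lambda'$ of hyperbolic elements, with $a(F)$ in the unit ball around a point $b$, such that*
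$$|F|\ge(\mathcal N(a)/C)^m,\qquad |b-m\bar a|\le Cm,\qquad \lambda(b)\ge4\ \text{ for all }\lambda\in\Phi .$$

*Proof.* Take a series $\Lambda=\Lambda_1\supset\dots\supset\Lambda_s=\Lambda'$, $s\ge2$, with abelian quotients. Start with a finite subset of $\Lambda_i$ whose Cartan projections lie in the unit ball around $a$. Mark it, and form the products of $k$ letters. Their images in $\Lambda_i/\Lambda_{i+1}$ take polynomially many values, and their Cartan projections lie in polynomially many unit balls. Keep a largest class $E$ with a common image and a common ball.

Now form the products $\gamma\cdot f\gamma'^{-1}f'$, where $\gamma,\gamma'\in E$ and the second factor is marked. They lie in $\Lambda_{i+1}$. By (2.3) and (2.4), there are at least $|E|^2/C$ of them, with Cartan projections $2k\bar a+O(k)$ in a set of bounded diameter. By (2.5), we have lost only a bounded factor per original letter.

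Iterate down the series. Finally, multiply by a power $h^j$ with $j=O(m)$, and mark once more. ∎

**Proposition 4.2** (growth bound). $\mathcal N(a)\le Ce^{\chi(\bar a)}$.

This is an analogue of Ruelle's entropy inequality [Rue]. The image of a fixed ball under a word of length $k$ passes within polynomial distance of the origin, and we can compute its volume there. Properness then limits the number of such images.

To find the relevant points, we solve the orbit equation by the Lyapunov–Perron formula, called the split-propagate expansion in [Ni]. A related use for affine actions is the neutralized section of [GLM].

*Proof.* By Lemma 4.1, it suffices to show $|F|\le Ce^{\chi(b)}$, with $C$ independent of $F$.

Take a word $g_1\cdots g_k$ in $F$, with the elements $c_j\in S$ of Lemma 2.2. By (2.1), an orbit $z_{j-1}=c_{j-1}^{-1}g_jc_jz_j$ in $W$ satisfies
$$z_{j-1}^{(i)}=d_jz_j^{(i)}+p_{ij}\big(z_j^{(1)},\dots,z_j^{(i-1)}\big),$$
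with coefficients bounded in terms of $F$. Prescribe the nonpositive weight components of $z_k$ and the positive weight components of $z_0$, in unit balls.

Solve for one $i$ at a time. Propagate the nonpositive components from $j=k$ toward $0$, and the positive components from $j=0$ toward $k$. The first propagation does not expand, and the second contracts by at least $e^{-1}$ per step. By induction on $i$,
$$|z_j|\le C_F(1+k-j)^C .$$
So $z_k$ lies in a fixed ball $B_F$, and $|z_0|\le C_Fk^C$.

The map from the prescribed data to $z_0$ is triangular and injective. Its Jacobian is $e^{-\chi(\sum a_j)}\ge(Ce^{\chi(b)})^{-k}$. Hence, after enlarging $B_F$, each product maps $B_F$ onto a set meeting the ball of radius $C_Fk^C$ in volume at least $c(Ce^{\chi(b)})^{-k}$. The translates of $B_F$ overlap with bounded multiplicity. By (2.5),
$$(|F|/C)^k\,(Ce^{\chi(b)})^{-k}\le C_Fk^C .$$
Let $k\to\infty$. ∎

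We also need the contracting part of this solution in the fibers of $X_1$. Fix $y_0\in X_0$ and a word in hyperbolic letters with $\lambda(a_j)\geq1$ for $\lambda\in\Phi$. Put $y_j=g_j^{-1}y_{j-1}$, and use the coordinate $z_j=c_j^{-1}z$ on the fiber over $y_j$. Then $g_j$ becomes an affine map $z_j\mapsto z_{j-1}$ with linear part $d_j$, so the weight components decouple.

Let $\sigma_j$ be the orbit of the negative components with $\sigma_k=0$. Then *$\sigma_0$ depends only on $y_0$ and the product*. If each $g_j$ maps some point of norm at most $r_j$ to another such point, then
$$|\sigma_i^{-\lambda}|\le C\sum_{j>i}r_j\,e^{-\lambda(a_{i+1}+\dots+a_{j-1})},\qquad\lambda\in\Phi.\tag{4.2}$$

### 4.3. Tiles cannot cover

Let $B\subset X_1$ be compact, with projection $B_0\subset X_0$. Call $\gamma B$ a *tile of type $\mathcal C$* if $\mu(\gamma)\in\mathcal C$. Let $V_R$ be the ball of radius $R$ in $V$.

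**Proposition 4.3** (covering bound). *Suppose that $\Lambda$ acts properly on $X_1$. For all large $R$, there is $y\in B_0$ such that the tiles of type $\mathcal C$ cover less than half of the volume of $\{y\}\times V_R$.*

A covering would supply many letters, and we concatenate them to beat Proposition 4.2. The difficulty is that different words can have the same product. So we insert buffers that make $\sigma_j$ bounded in some directions. Each letter can then be recovered from the product and a short label.

*Proof.* Suppose that the assertion fails for arbitrarily large $R$. For $y\in B_0$, let $T(y)$ consist of the marked versions of those $\gamma$ of type $\mathcal C$ whose tiles meet $\{y\}\times V_R$. For fixed $R$, all $T(y)$ lie in one finite set. Each $t\in T(y)$ satisfies $t^{-1}y\in B_0$, and maps a bounded point to a point $z(t)$ over $y$ with $|z(t)|\le CR$.

A slice of a tile lies in an ellipsoid whose axes are comparable to the singular values. Comparing volumes gives
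$$\sum_{t\in T(y)}e^{-\chi(a(t))}\,\Pi(t)\ge cR^{\dim V},\qquad \Pi(t)=\prod_{\lambda\in\Phi}\min\big(R,e^{\lambda(a(t))}\big).\tag{4.3}$$

*Buffers.* Call $\lambda\in\Phi$ *costly* if $\mathcal N(a)\le Ce^{\chi(a)-c\lambda(a)}$ on $\mathcal C$ for some $c,C>0$, and *cheap* otherwise. Taking a geometric mean of these bounds gives
$$\mathcal N(a)\le Ce^{\chi(a)-\rho(a)}\quad\text{on }\mathcal C,\tag{4.4}$$
where $\rho$ is a small positive multiple of the sum of the costly weights. If there are none, this is Proposition 4.2.

The number $s$ of cheap weights is positive. Otherwise $\sum e^{-\chi(\mu(\gamma))}$ would converge over the elements of type $\mathcal C$, contradicting (4.3). By (4.1), every cheap weight is $\iota$-invariant.

Fix a small $\eta>0$. Below, $C$ is independent of $\eta$ and $R$, and $C_\eta$ is independent of $R$. For a cheap $\lambda$, the ratio $\mathcal N(a)/e^{\chi(a)-\eta\lambda(a)}$ is unbounded on $\mathcal C$. By Proposition 4.2, it is large only where $\lambda(a)$ is large. So Lemma 4.1 gives $F_\lambda\subset\Lambda'$ and $b_\lambda$ with
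$$|F_\lambda|\ge e^{\chi(b_\lambda)-2\eta\lambda(b_\lambda)},\qquad\lambda(b_\lambda)\ge1/\eta .$$
A *buffer* consists of $\lceil2\log R/\lambda(b_\lambda)\rceil$ letters of $F_\lambda$ for each cheap $\lambda$, the weights being taken in a fixed order. Its length is $l\le C\eta\log R+C$. Give each letter of $F_\lambda$ the mass $e^{-\chi(b_\lambda)}$, and multiply masses along words. Then the buffers have total mass at least $R^{-C\eta}/C_\eta$.

*Words.* Fix $y_0\in B_0$. A *block* is a letter $t\in T(y)$, where $y$ is the current base point, followed by a buffer. The next base point is $t^{-1}y$. Put
$$\kappa(t)=e^{\rho(a(t))}R^{\dim V-s}/\Pi(t),$$
and give $t$ the mass $e^{-(\chi-\rho)(a(t))}/\kappa(t)$. By (4.3), the words of $k$ blocks have total mass at least
$$\big(R^{s-C\eta}/C_\eta\big)^k.\tag{4.5}$$

*Labels.* Fix the product $g$ of such a word. This fixes $c_0$ and $\sigma_0$. Let $t$ be a possible first letter, and write $z=c_0^{-1}z(t)$ and $a=a(t)$. Since a buffer follows $t$, (4.2) gives
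$$|\sigma_1^{-\lambda}|\le C_\eta\ \text{ for cheap }\lambda,\qquad |\sigma_1^{-\lambda}|\le C_\eta R\ \text{ for costly }\lambda.$$
In particular, $|z^{-\lambda}-\sigma_0^{-\lambda}|\le C_\eta Re^{-\lambda(a)}$. The *label* of $t$ records:

1. for each $\lambda\in\Phi$, the integer $i_\lambda=\lfloor\min(\lambda(a),\log R)\rfloor$, and $z^\lambda$ to precision $e^{i_\lambda}$;
2. the zero weight component of $z$, to precision $1$;
3. for each costly $\lambda$, the integer $j_\lambda=\lfloor\lambda(a)\rfloor$, and $z^{-\lambda}$ to precision $e^{-j_\lambda}$.

For given integers $i_\lambda$ and $j_\lambda$, there are at most $C_\eta R^{\dim V-s}/\Pi(t)$ labels.

Suppose that two possible first letters $t,t'$ have the same label. Let $x$ be the point over $y_0$ whose cheap negative components are those of $\sigma_0$, and whose other components are those of $z$. Component by component, both $t^{-1}x$ and $t'^{-1}x$ are bounded by $C_\eta$. By properness, each label belongs to at most $C_\eta$ letters. The factor $e^{-\rho}$ makes the sum over the $j_\lambda$ converge, so
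$$\sum_{t\text{ possible}}\kappa(t)^{-1}\le C_\eta(\log R)^{|\Phi|}.$$

Once $t$ is chosen, (2.4) leaves at most $C^l$ choices for the buffer. Repeat this for each block and use (2.3). The words with product $g$ have total mass at most
$$Ce^{-(\chi-\rho)(\mu(g))}\big(C_\eta R^{C\eta}(\log R)^{|\Phi|}\big)^k .$$
For large $k$, $\mu(g)$ lies in $\mathcal C$ and has norm $O(k)$. By (4.4), the sum over $g$ of $e^{-(\chi-\rho)(\mu(g))}$ is polynomial in $k$. Comparing with (4.5) and letting $k\to\infty$ gives
$$R^{s-C\eta}\le C_\eta(\log R)^{|\Phi|}.$$
This is false for small $\eta$ and large $R$. ∎

## 5. Non-split extensions

In case (II), $\Lambda$ acts properly on $X$, but not a priori on $X_1$. This section shows that the two spaces coincide.

### 5.1. Balanced returns

A sequence of *balanced returns* is a sequence of distinct $\gamma_i\in\Lambda$ such that $\gamma_iK\cap K\ne\emptyset$ for a fixed compact $K\subset X_1$, and $\mu(\gamma_i)-\iota\mu(\gamma_i)$ is bounded.

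**Lemma 5.1** (existence of balanced returns). *If the fibers of $X\to X_1$ have positive dimension, there is a sequence of balanced returns.*

For $\mathbb R^{3,3}$, the reason is the extra decay in (4.1). Unbalanced elements are too rare to account for all returns.

*Proof.* Choose a relatively compact open set $B\subset X$ with $\Lambda B=X$, whose image in $X_1$ has the form $B_1=B_0\times V_r$. A noncompact fiber meets infinitely many translates of $B$. This proves the lemma when $\iota=1$.

Let $V_e=\mathbb R^{3,3}$, and write $\mu_3=\lambda_3\circ\mu$. If the lemma fails, then

(∗) $|\mu_3(\gamma)|\to\infty$ as $\gamma\to\infty$ among the returns of any fixed compact subset of $X_1$.

Write $X_1=U/H_1$. The center of $N_{H_1}(H)/H$ is a nonzero vector group. It acts freely and properly on $X$ along the fibers, and $G$ permutes its orbits by affine maps. Take a straight line in the orbit through $x\in B$. On it choose points $x_i\in\gamma_iB$, $i\in\mathbb Z$, at unit spacing for a $\Lambda$-invariant Riemannian metric, with $x_0=x$ and $\gamma_0=1$.

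The elements $\gamma_i^{-1}\gamma_{i+1}$ lie in a fixed finite set. Conversely, if $\gamma_i^{-1}\gamma_j$ is bounded, then $\gamma_i^{-1}[x_i,x_j]$ is a bounded straight segment, so $|i-j|$ is bounded. By (∗), $|\mu_3(\gamma_i^{-1}\gamma_j)|\to\infty$ as $j-i\to\infty$. This quantity changes by a bounded amount with each step in $i$ or $j$, so its sign is eventually constant. Since $\mu_3(\gamma^{-1})=-\mu_3(\gamma)$, the numbers $\mu_3(\gamma_j)$ tend to $+\infty$ at one end of the line.

Hence, for every large $\tau$, the set $B_1$ is covered by finitely many tiles $\gamma B_1$ with $|\mu_3(\gamma)-\tau|\le C$. Use the type $\lambda_3\ge0$. Let $T(y)$ consist of the marked versions of those $\gamma$ whose tiles meet $\{y\}\times V_r$. Comparing volumes as in (4.3), and using (4.1), gives
$$\sum_{t\in T(y)}e^{-(\lambda_1+\lambda_2)(a(t))}\ge ce^{\tau}.$$
Here and below, constants do not depend on $\tau$.

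Form words of $k$ such letters as before, but without buffers. By (4.2), all $\sigma_j$ are bounded. Suppose that two words with the same product begin with $t$ and $t'$. The point with negative components $\sigma_0$ and other components zero has bounded images under both $t^{-1}$ and $t'^{-1}$. So $t^{-1}t'$ is a return of a fixed compact set.

By (2.4), $t^{-1}t'$ differs by bounded factors from an element of $A$ on which $\lambda_3$ is bounded. Since $|\mu_3|$ is the smallest of the three coordinates in absolute value, $\mu_3(t^{-1}t')$ is bounded. By (∗), the first letter has at most $C$ possible values.

So the sum of $e^{-(\lambda_1+\lambda_2)(\mu(g))}$ over the distinct products $g$ is at least $(ce^\tau)^k$, after decreasing $c$. By Proposition 4.2, this sum is polynomial in $k$. For large $\tau$ this is a contradiction. ∎

### 5.2. Four passages

**Proposition 5.2** (cancellation). *There is no sequence of balanced returns. Hence $X=X_1$.*

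A return $\delta$ moves points along $V_1$ by an affine function $\phi$ of the position in $V_2/V_1$, and we have no bound on $\phi$. However, any affine function satisfies $\phi(x_1)-\phi(x_2)-\phi(x_3)+\phi(x_4)=0$ whenever $x_1-x_2-x_3+x_4=0$. We look for an orbit that passes through $\delta,\delta^{-1},\delta^{-1},\delta$ at four such points. Algebraically, we invert a Fox derivative [Fox] of this word.

*Proof.* We work in $\mathbb R^n$, and now write $V=V_2/V_1=V_e\oplus V_c$. The kernel of $\Gamma\to\Lambda$ is cocompact on the preimage of any compact subset of $X$. So balanced returns lift to elements $\zeta_i\in\Gamma$ that map a bounded point of $\mathbb R^n/V_1$ to a bounded point.

*The limit graph.* Pass to a subsequence along which each $\lambda(\mu(\zeta_i))$ converges in $[-\infty,\infty]$. This splits $V$ as $V^-\oplus V^0\oplus V^+$, where $V^0$ collects the finite limits. Since the sequence is balanced, $w_0V^\pm=V^\mp$ and $w_0V^0=V^0$. By the Cartan decomposition, the graphs of the linear parts converge along a subsequence. Up to fixed elements of the Levi subgroup acting on the two factors, the limit is
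$$P=\{(v^-+v^0,\ v^++v^0)\}\subset V\oplus V .$$

*Moving into $\Gamma'$.* Put $\delta_i=\zeta_if\zeta_i^{-1}\in\Gamma'$, with $f\in\Gamma'$ Zariski generic. The first projection of the limit graph and its image under $f$ span $V$, because this holds for a conjugate of $w_0$. So, for large $i$, the affine graph of $\zeta_i$ contains two bounded points whose first components are related by $f$. Their second components give a bounded return of $\delta_i$.

For generic $f$ we also have $\mu(\delta_i)=\mu(\zeta_i)+\iota\mu(\zeta_i)+O(1)$. Thus the $\delta_i$ are again unbounded and balanced. From now on, $V^\pm$, $V^0$ and $P$ refer to them.

*The linear system.* Each element of $\Gamma'$ preserves every coset of $V_2$. In coordinates $V\oplus V_1$ on a coset, it acts by $(x,z)\mapsto(\gamma x,z+\phi_\gamma(x))$, with $\phi_\gamma$ affine. Work in the coset containing the bounded return of $\delta_i$.

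For $f_1,f_2,f_3\in\Gamma'$, we seek four points $p_j=(x_j,x_j')$ on the affine graph of $\delta_i$ in $V\oplus V$ such that
$$x_2'=f_1x_1',\qquad x_3'=f_2x_2,\qquad x_4=f_3x_3,\qquad p_1-p_2-p_3+p_4=0.\tag{5.1}$$
This is a square linear system with bounded constant terms. We claim that its limit is nonsingular for Zariski generic $(f_1,f_2,f_3)$. It suffices to check this for one triple in the complexified Levi subgroup of $\hat G'$. Absorbing the fixed factors into the $f_j$, we may take the limit graph to be $P$.

Let $k_1,k_2$ generate a dense subgroup of the product of the compact factors of that Levi subgroup. Let $t$ be a generic element of the compact torus in $A_{\mathbb C}$. Put $g_1=w_0k_1$ and $g_2=w_0tk_2$. They are unitary for a common Hermitian form.

They have no common nonzero fixed vector. On $V_c$, this follows from (II). On $V_e$, such a vector would have weight zero and be fixed by $w_0$. But $\mathbb R^{3,3}$ has no zero weight, and $w_0=-1$ on the zero weight line of $\mathbb R^{4,3}$. By strict convexity of the norm, $2-g_1-g_2$ is invertible.

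Take $f_1=g_1$, $f_2=g_2g_1^{-1}$ and $f_3=g_2^{-1}$. Then $f_2$ preserves the splitting, while $f_1$ and $f_3$ exchange $V^\pm$. The first three homogeneous equations give
$$v_1^+=v_2^+=v_3^+=0,\qquad v_2^-=v_3^-=v_4^-=0,\qquad (v_2^0,v_3^0,v_4^0)=(g_1v_1^0,\ g_2v_1^0,\ v_1^0).$$
The fourth gives $v_1^-=v_4^+=0$ and $(2-g_1-g_2)v_1^0=0$. This proves the claim.

*The contradiction.* Fix a generic triple in $\Gamma'$. For large $i$, (5.1) has a bounded solution. The element
$$\omega_i=\delta_if_3\,\delta_i^{-1}f_2\,\delta_i^{-1}f_1\,\delta_i$$
maps $(x_1,0)$ to $(x_4',z)$, where
$$z=\phi_{\delta_i}(x_1)-\phi_{\delta_i}(x_2)-\phi_{\delta_i}(x_3)+\phi_{\delta_i}(x_4)+O(1)=O(1).$$
By properness on $\mathbb R^n$, the $\omega_i$ lie in a finite set.

On the other hand, let $\pi_\pm$ be subsequential limits of $\delta_i^{\pm1}/\|\delta_i^{\pm1}\|$ on $V_e$. By irreducibility, $\pi_+f_3\pi_-f_2\pi_-f_1\pi_+\ne0$ for a generic triple. Hence $\|\omega_i\|\to\infty$, a contradiction.

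By Lemma 5.1, the connected fibers of $X\to X_1$ are therefore points. ∎

## 6. Proof of the main theorems

**Theorems 1 and 2.** *An affine crystallographic group of $\mathbb R^n$ is virtually polycyclic if $n\le8$, or if its linear part lies in $O(p,q)$ with $q\le4$.*

*Proof.* A counterexample falls under case (I) or (II) of Proposition 3.5. In both cases $X=X_1$, by definition or by Proposition 5.2. So $\Lambda$ acts properly on $X_1$, and the translates of some compact set $B$ cover $X_1$.

In case (I), there is one fiber and there are at most two types. By Proposition 4.3, each type covers less than half of a large ball, a contradiction.

In case (II) with $V_e=\mathbb R^{4,3}$, there is one type. Its tiles cover every fiber, again contradicting Proposition 4.3.

In case (II) with $V_e=\mathbb R^{3,3}$, apply Section 3.1 with $J=G'$, $\Delta=\Lambda'$ and $D_0=1$. The orbit $Jo$ lies in the fiber through $o$, which is a quotient of $V_e\oplus V_c$. The torus $A_0$ fixes no nonzero vector of $V_e$, and $M_0$ fixes none of $V_c$. This contradicts Proposition 3.2(a). ∎

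## 7. A future direction: two interacting factors

The general conjecture remains open. In dimension nine, an exceptional module can be joined by a second nonsolvable composition factor in a non-split extension. An example is $\mathbb R^{4,3}$ together with the standard module of $SL_2(\mathbb R)$.

If the second factor lies below $V_e$, the four terms in Section 5.2 are twisted by different matrices and no longer cancel. If it lies above, we lose the subgroup $\Lambda'$ that preserves every fiber and supplies the markers and buffers. Extending the method seems to require a replacement for one of these two devices.

## Appendix A. Dense projections

We keep the notation of Section 3.1.

**Lemma A.1** (closed semigroups).

*(a) For every nonempty open $O\subset D_0$, the set $\Delta_O$ of elements of $\Delta$ projecting into $O$ is Zariski dense in $J$.*

*(b) Let $\pi:J_1\to D_0$ be a surjection of real algebraic groups, up to finite covers. Let $T\subset J_1$ be a closed Zariski dense semigroup with dense image. If $\pi|_T$ is proper, then $T$ is an open subgroup and $\ker\pi$ is compact.*

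*Proof.* (a) As $O$ shrinks to $1$, the Zariski closures of $\Delta_O$ stabilize at a subgroup. It contains $\Delta$, because each such $\Delta_O$ generates $\Delta$. Translating gives the claim for other $O$.

(b) The image $\pi(T)$ is closed, so it equals $D_0$. The compact semigroup $T\cap\ker\pi$ is a group, so $T$ is a group. Its identity component is the product of a semisimple group and a compact torus. Hence $T$ has the same dimension as its Zariski closure. ∎

**Lemma A.2** (admissible elements). *The group $\Delta$ contains an admissible element.*

The proof adapts the minimal-rank argument of Goldsheid and Margulis [GM], while keeping the $D_0$-component bounded.

*Proof.* Take a maximal set $\Theta$ of simple roots of $S_0$ that tend to infinity on the Cartan projections of a sequence $g_i\in\Delta$ bounded in $D_0$. Let $L_\Theta\subset S_0$ be the corresponding Levi subgroup, with split center $A_\Theta$. Along a subsequence, the image of $g_i$ in $D_0\times S_0$ is $x_ie^{a_i}y_i$, with $a_i\in\mathfrak a_\Theta$, $x_i\to x$ and $y_i\to y$.

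Let $T\subset D_0\times L_\Theta/A_\Theta$ be the closed semigroup generated by the $[yfx]$, for $f\in\Delta$ with $yfx$ in the big cell. It is Zariski dense, and its image in $D_0$ is dense by Lemma A.1(a). Up to the fixed factors $x,y$, its elements are limits of the Levi components of products $g_if_1g_i\cdots f_mg_i$.

If $T\to D_0$ were not proper, a diagonal sequence of these products would enlarge $\Theta$. By Lemma A.1(b), $L_\Theta/A_\Theta$ is compact. So $\Theta$ contains every simple root.

For large $i$, the element $g_if$ is therefore loxodromic in $S_0$. Its Jordan projection is $a_i+a([yfx])+o(1)$. Pass to a subsequence on which each $\lambda(a_i)$ converges in $[-\infty,\infty]$. For Zariski generic $f$, no nonzero weight vanishes on this projection when $i$ is large. By Lemma A.1(a), we may also require the $D_0$-component of $xyf$ to be regular elliptic, which is an open condition. Then $g_if$ is admissible. ∎
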